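\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rm}[Thm]{Remark}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\cR{{\mathcal R}}
\def\cO{{\mathcal O}}

\begin{document}

\title[]{Rational models of smooth manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In this paper we show that every finitely presented group is the fundamental group of the real part of a nonsingular projective variety which is birational to projective space over $\R$. We also show that Nash's rationality conjecture, which is false in dimensions two and three, becomes true in these dimensions after multiplying by a highly connected closed manifold.
\end{abstract}

\maketitle
\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a compact nonsingular real algebraic set. It is called {\it rational} if it is birational to $\R^n$ over $\R$. By \cite{h} these sets are the real parts of the nonsingular projective varieties which are birational to $\P^n$ over $\R$. Nash conjectured that every closed connected manifold has a {\it rational model}, i.e.\ is diffeomorphic to such an $X$ (\cite{n}). This is false, and as with the transcendental submanifolds of \cite{ak3} the obstructions come from the nonsingular projective complexification. They exclude the orientable surfaces of genus $\geq 2$ (\cite{c}), most orientable $3$-manifolds (\cite{k1}), and by a theorem of Viterbo the orientable hyperbolic manifolds of higher dimension (see \cite{kh}).

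In this paper we show that no restriction on the fundamental group survives when the dimension is allowed to grow: every finitely presented group is the fundamental group of a rational $X$ (Theorem \ref{groups}). We also prove a stable form of Nash's conjecture in dimensions $\leq 3$. That is, if $N$ is any closed connected manifold of dimension $\leq 3$, then $N\times F$ has a rational model for some closed manifold $F$, which can be taken as highly connected as we like (Theorem \ref{low}). Rationality over $\R$ is the whole difficulty here, since varieties $z_1^2+\dots+z_k^2=f(x)$ easily give examples which are rational over $\C$. Both results follow from Theorem \ref{main}, which makes nonprojective modifications projective at the cost of the factor $F$.

\section{Preliminaries}

For a real algebraic set $X$ let $P(X)$ and $\cR(X)$ denote its rings of polynomial and regular (entire rational) functions. Zariski open subsets of algebraic sets are regarded as algebraic sets. We use the following facts from \cite{bcr}, besides the \L ojasiewicz inequality and the polynomial growth of semialgebraic functions.

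\begin{itemize}
\item[(A)] Let $K$ be the function field of an irreducible algebraic set. Call a symmetric matrix over $K$ {\it positive} if it is positive definite on a nonempty Zariski open subset. Such a matrix is a sum of matrices $vv^t$ with $v$ a column vector over $K$ (diagonalize and apply Artin's theorem).
\item[(P)] Let $\varphi$ be an element of a finitely generated $\R$-algebra which is positive at all real points. Then $\omega\varphi=\omega'$, where $\omega$ and $\omega'$ are each $1$ plus a sum of squares. Hence $\varphi=\omega^{-2}(1+\sum a_i^2)$ for some $a_i$ in the algebra.
\end{itemize}

Nash's conjecture on approximating submanifolds of $\R^n$ was recently proved by Banecki \cite{b1}. For the rationality conjecture several weak forms are known. Any two closed connected manifolds of the same dimension are related by smooth blowups and blowdowns (\cite{ak2} and \cite{bm} in dimension three, \cite{m} in general), and $3$-manifolds have singular rational models \cite{bm}. The result closest to ours is the main theorem of \cite{k2}:

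\begin{Thm}[Koll\'ar]\label{kollar}
Every closed connected $3$-manifold is diffeomorphic to the real part of a smooth proper algebraic space over $\R$ which is birational to $\P^3$.
\end{Thm}

We also need the following consequence of \cite{b2}, noted in its introduction.

\begin{Thm}[Banecki]\label{spray}
If $X$ is a nonsingular rational real algebraic set, there are an algebraic vector bundle $E$ over $X$ and a regular map $E\to X$ which sends $0_x$ to $x$, and whose restriction to each fiber $E_x$ is a submersion at $0_x$.
\end{Thm}

The next two lemmas are our source of rational varieties. The first combines the classical projection of an intersection of quadrics from a linear subspace with a theorem of Pfister.

\begin{Lem}\label{quadrics}
Let $K$ be as in (A), and let $L_0,L_1$ be symmetric $r\times r$ matrices over $K$ with $L_0$ positive and $L_1\neq0$. Let $V$ be the variety of pairs $(\tau,U)$, where $U$ is an $(\ell-1)\times r$ matrix and $U^tU=L_0+\tau L_1$ is invertible. If $\ell$ is a large power of $2$, then $V$ is irreducible and $V\times\A^\ell$ is rational over $K$.
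\end{Lem}

\begin{proof}
Let $\Pi$ be the plane spanned by $1\oplus L_0$ and $0\oplus L_1$ in the space $\mathrm{Sym}$ of symmetric matrices of size $r+1$. Let $\Gamma$ be the set of $\ell\times(r+1)$ matrices $\hat U$ with $\hat U^t\hat U\in\Pi$, and let $\Gamma^\circ$ be the open subset where $\hat U^t\hat U$ is invertible. Both $V$ and $\Gamma^\circ$ are irreducible, since they are fibered over open subsets of a line and a plane with fibers homogeneous under $SO_\ell$. By \cite{p}, for a vector $z$ of $\ell$ variables there is a square matrix $S$ over $\R(z)$ with first column $z$ and $S^tS=|z|^2I$. So $(\tau,U,z)\mapsto S(1\oplus U)$ is a birational map from $V\times\A^\ell$ to $\Gamma^\circ$.

By (A) we can write $1\oplus L_0=U_0^tU_0$, where $U_0$ has rank $r+1$. Fix $a>\dim\mathrm{Sym}$. For $\ell$ large we can divide the rows of $\hat U$ into $a$ blocks of the size of $U_0$ and a remainder. Write the $i$-th block as $U_i+x_iU_0$, with $U_i$ in a fixed hyperplane not containing $U_0$, and let $U'$ be the value of $\hat U$ at $x=0$. Since $U_0^tU_0\in\Pi$, the equations of $\Gamma$ are
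$$U'^{\,t}U'+\sum x_i\,(U_0^tU_i+U_i^tU_0)\equiv 0 \pmod \Pi .$$
They are affine linear in $x$. The map $U_i\mapsto U_0^tU_i+U_i^tU_0$ is onto $\mathrm{Sym}/\Pi$, so for general $U'$ they have maximal rank. Over these $U'$ the set $\Gamma$ is an affine bundle with fibers of positive dimension, hence is rational. This open subset of $\Gamma$ meets $\Gamma^\circ$, because along a $K$-rational line in a fiber the leading term of $\hat U^t\hat U$ is a nonzero multiple of $1\oplus L_0$. So $\Gamma^\circ$ is rational.
\end{proof}

\begin{Lem}\label{pencil}
Let $X$ be a nonsingular irreducible algebraic set, $\sigma\colon X\to\R^m$ a regular map, and $0<R_1<\dots<R_d$ constants. Let $p\in\cR(X)[t_1,\dots,t_m]$ have degree $\leq 2d$. Suppose that for all $x\in X$
$$|\sigma(x)|^2<R_1,\qquad p(x,\sigma(x))>0,\qquad (-1)^kp(x,t)>0\ \text{ when }\ |t|^2=R_k .$$
Put $Q_k=R_k-|t|^2$ and $f=p/(Q_1\cdots Q_d)$. Then:

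(i) Each ray from $\sigma(x)$ meets $p(x,\cdot)=0$ exactly once in the ball $Q_1>0$, and it does so transversally.

(ii) There is a diagonal matrix $D$ with first entry $f$, whose other entries are $1,Q_1,\dots,Q_d$, each repeated at least once, with the following property. For $\ell$ a large power of $2$ let $V$ be the variety of triples $(x,t,U)$, where $U$ has $\ell-1$ rows and $U^tU=D(x,t)$ is invertible. Then $V\times\A^\ell$ is birational to the product of $X$ and an affine space.
\end{Lem}

\begin{proof}
On a line through $\sigma(x)$ the polynomial $p$ changes sign $d$ times on each side of $\sigma(x)$. This accounts for all of its roots, and (i) follows.

Put $t=\sigma+\tau v$ with $v=(1,v_2,\dots,v_m)$, and let $K=\R(X)(v_2,\dots,v_m)$, so that $\R(X)(t)=K(\tau)$. As a function of $\tau$, $f$ has no pole at infinity. So by partial fractions
$$f=f(0)+f'(0)\tau-\tau^2\sum_k\lambda_k/Q_k$$
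with $\lambda_k\in K[\tau]$ of degree $\leq1$. At a root $\theta$ of $Q_k$ we have
$$-\theta^2\lambda_k(\theta)=p(\theta)\Big/\prod_{i\neq k}(R_i-R_k)<0 .$$
Let $u=v\cdot t$. Then $q=|v|^2Q_k+u^2$ is a positive element of $K$, and the roots of $Q_k$ are $u=\pm\sqrt q$. Write $\lambda_k=\alpha-2\beta u$. We have just seen that $\alpha>2|\beta|\sqrt q$, so the matrix
$$\begin{pmatrix}\alpha/2&\beta\\ \beta&\alpha/2q\end{pmatrix}$$
is positive. By (A), $\lambda_k$ is then a sum of terms $a^2+qb^2-2abu$ with $a,b\in K$. Now
$$\frac{a^2+qb^2-2abu}{Q_k}=b^2|v|^2+\frac{(a-bu)^2}{Q_k}=n^tB_k^{-1}n,\quad\text{where}\quad B_k=\begin{pmatrix}R_k&t^t\\ t&I_m\end{pmatrix},\ \ n=\begin{pmatrix}a\\ bv\end{pmatrix}.$$
Let $B$ be the direct sum of one copy of $B_k$ for each term of each $\lambda_k$, and stack the corresponding vectors $n$ into a single vector $\mathbf n$. The matrix
$$\begin{pmatrix}f(0)+f'(0)\tau&\tau\mathbf n^t\\ \tau\mathbf n&B\end{pmatrix}$$
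is affine linear in $\tau$, nonconstant, and positive at $\tau=0$. By completing squares it is congruent over $K(\tau)$ to $f\oplus B$, and $B_k$ is congruent to $Q_k\oplus I_m$. So (ii) follows from Lemma \ref{quadrics}.
\end{proof}

\section{Modifications}

Let $X$ be a compact nonsingular irreducible algebraic set, and let $Y$ be a nonsingular algebraic set of the same dimension, possibly reducible and noncompact. Let $A\subset X$ and $B\subset Y$ be compact nowhere dense algebraic subsets with complements $X^\circ$ and $Y^\circ$. Fix $h\in P(X)$ with $h\geq0$ and $h^{-1}(0)=A$. Let $j\colon Y^\circ\to X^\circ$ be a regular local diffeomorphism. We use it to regard functions on $X^\circ$ as functions on $Y^\circ$. Suppose that:

\begin{itemize}
\item[(a)] There are open sets $O_A\supset A$ and $O_B\supset B$ such that $j$ maps $O_B-B$ diffeomorphically onto $O_A-A$. For $y\in O_B-B$ we have $j(y)\to A$ if and only if $y\to B$.
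\item[(b)] For every $\varphi\in\cR(Y^\circ)$ and every $e$ there is $\varphi_0\in\cR(X^\circ)$ with $\varphi-\varphi_0=O(h^e)$ near $B$.
\end{itemize}

Then $N=X^\circ\cup_jO_B$ is a closed manifold, which we call a {\it modification} of $X$. Note that $j$ need not be birational. All estimates $O(\cdot)$ below are meant near $B$. By the \L ojasiewicz inequality every element of $\cR(Y^\circ)$ is $O(h^{-k})$ for some $k$. Hence the functions satisfying (b) form a ring. If $\varphi$ is in this ring and has no zeros, then so is $1/\varphi$, since we can approximate it by $\varphi_0/(\varphi_0^2+h^k)$. So it is enough to check (b) on polynomials.

\begin{Thm}\label{main}
Let $N$ be a modification of $X$, and let $q$ be an integer. Then there is a $q$-connected closed manifold $F$ such that $N\times F$ is diffeomorphic to a compact nonsingular algebraic set which is birational to the product of $X$ and an affine space.
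\end{Thm}

We will construct an affine bundle over $N$ which has many regular functions, in the spirit of Jouanolou's trick \cite{j}. In this bundle we cut out a disc bundle by a polynomial to which Lemma \ref{pencil} applies.

\begin{proof}
{\it Step 1.} Call $g\in P(Y)$ a {\it denominator} if $g\geq0$ and $g^{-1}(0)=B$. If we invert an element of $P(Y)[1/g]$ which has no zeros on $Y^\circ$, we get a ring of the same form.

We will choose a ring $R=P(X)[1/h_0]$ with $h_0^{-1}(0)=A$, and a vector $s=(s_1,\dots,s_m)$ of elements of $\cR(Y^\circ)$ which are bounded near $B$. Call $\varphi\in\cR(Y^\circ)$ {\it liftable} if for every $e$ there is a {\it lift} $\tilde\varphi\in R[t_1,\dots,t_m]$ such that the expansion of $\tilde\varphi-\varphi$ in powers of $t-s$ has only terms of degree $\geq2$, with coefficients $O(h^e)$. In that case $\tilde\varphi(0)\in R$ differs from $\varphi$ by $O(h^e)$. The liftable functions form an $R$-algebra, and they stay liftable if we enlarge $R$ or lengthen $s$.

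We claim that there are $R$, $s$, a denominator $g$, a polynomial $c\geq1$ on $Y$, a positive function $w\in R$ and a constant $C>0$ such that:
\begin{enumerate}
\item $P(Y)[1/g]$ contains $R$ and the entries of $cs$, and all of its elements are liftable;
\item $wg\to1$ at $B$;
\item $|s|^2-C\in gP(Y)$.
\end{enumerate}

The complexification of $j$ is \'etale at every point of $Y^\circ$. So there is a denominator $g_0$ such that $T=P(Y)[1/g_0]$ is an \'etale $P(X)$-algebra. Let $z$ be a vector of generators of $T$, and write $T=P(X)[t]/J$. Since $T$ is smooth over $P(X)$, the map $P(X)[t]/J^2\to T$ has a section. Let $\Psi(t)$ be a vector of polynomials over $P(X)$ which represents the image of $z$. Since $T$ is unramified, the composite $T\to P(X)[t]/J^2\to T[t]/(t-z)^2$ is the inclusion of the constants. Thus
$$\Psi(t)-z=\sum_{|\alpha|\geq2}c_\alpha(t-z)^\alpha,\qquad c_\alpha\in T .$$
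Choose $k\geq 0$ with all $c_\alpha=O(h^{-k})$. By (b) there is a vector $z_0$ over $\cR(X^\circ)$ such that $\xi=(z-z_0)/h^{k+1}$ is bounded near $B$. Start with $s=\xi$ and with a ring $R$ containing $1/h$ and the entries of $z_0$. Then $z_0+h^{k+1}t-z=h^{k+1}(t-\xi)$. By induction the $n$-th iterate $\Psi^n(z_0+h^{k+1}t)$, $n\geq 1$, is a lift of $z$ with $e=k+2^n$. So all elements of the ring $RT$ are liftable.

The function $|\xi|^2$ is semialgebraic and locally bounded on $Y$, so there is $\beta\in P(Y)$ with $\beta>|\xi|^2$ on $Y^\circ$. Apply (P) in $RT$. We get $\beta-|\xi|^2=|\xi'|^2$ with $\xi'=(1/\omega,a_1/\omega,\dots)$, where $\omega\geq1$ and the $a_i$ lie in $RT$. Lengthen $s$ to $(\xi,\xi')$, and let $t_*$ be the variable corresponding to $1/\omega$.

Next we make $1/\omega$ liftable. By (b) we can enlarge $R$ so that it contains a function $\kappa$ with $1-\omega\kappa=O(h)$. By iterating $\kappa\mapsto\kappa(2-\tilde\omega(0)\kappa)$ we find, for any $e$, an element $\kappa$ of this same ring $R$ with $1-\omega\kappa=O(h^e)$. Fix one lift $\tilde\omega_1$ of $\omega$ and put $\mu=t_*(2-\tilde\omega_1t_*)$, so that $\mu\equiv1/\omega$ modulo $(t-s)^2$. The identity
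$$\kappa+(1-\tilde\omega\kappa)\mu-1/\omega=(1-\omega\kappa)(\mu-1/\omega)-(\tilde\omega-\omega)\kappa\mu$$
shows that $1/\omega$ is liftable. So all elements of $RT[1/\omega]=P(Y)[1/g_1]$ are liftable.

For an accurate lift $\tilde g_1$ and a large $n$, the function $h_1=\tilde g_1(0)^2+h^n\in R$ is positive on $X^\circ$, and $h_1/g_1^2\to1$ at $B$. For $a$ large, $g=g_1^{2a}h_1$ is a denominator divisible by $g_1$. Replace $R$ by $R[1/h_1]$ and put $w=h_1^{-a-1}$. Then (2) holds, and $P(Y)[1/g]$ contains $R$ and consists of liftable functions.

Finally choose $C>\max_B|\beta|$. The closed set $\{\beta\geq C\}$ misses $B$, so there is $\beta'\in P(Y)$ with $C-\beta+g\beta'>0$ on all of $Y$. By (P) in $P(Y)$ this function is $|\xi''|^2$, where $c\xi''$ is a polynomial vector for some polynomial $c\geq1$. Now $s=(\xi,\xi',\xi'')$ satisfies (1) and (3), and the claim is proved.

\smallskip
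{\it Step 2.} Let $u$ be the vector of coordinate functions on $Y$. Fix lifts with $e=1$ of $u$, $g$, $c$ and $cs$, and such a lift $\gamma$ of $1/g$. Put
$$\Phi=\tilde c\,t-\widetilde{cs},\qquad\rho=|t|^2-C,\qquad\eta=\tilde g^2+(1-\tilde g\gamma)^2 .$$
Then $\Phi-c(t-s)$ has only terms of degree $\geq2$ in $t-s$, with coefficients $O(h)$. The entries of $s$, and the coefficients of all these polynomials in powers of $t-s$, lie in $\cR(Y)[1/g]$. Choose $M$ so large that $g^{M-1}$ multiplies each of them into $\cR(Y)$.

Let $W\to N$ be the affine bundle obtained by gluing $X^\circ\times\R^m$, with fiber coordinate $t$, to $O_B\times\R^m$, with fiber coordinate $y$, by
$$t=s+g^My .$$
Let $\cO=\cR(Y)[y]$. In the second chart each of our lifts $\tilde\varphi$ lies in $\varphi+g^{M+1}\cO$. From this and (3) we get
$$\tilde u\in u+g\cO,\qquad\gamma^M\Phi\in cy+g\cO,\qquad\rho\in g\cO,\qquad\eta\in g\cO .\eqno(*)$$
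Since $g\geq0$, the elements of $g\cO$ vanish together with their differentials along $B\times\R^m$. Also $\eta>0$ on $X^\circ\times\R^m$. So if $x$ is the vector of coordinates on $X$ and $n$ is large, then
$$\psi=(\tilde u,\ \gamma^M\Phi,\ \eta,\ \eta^nx,\ \eta^nt)$$
is an injective immersion of $W$. Its components are in $R[t]$ and are regular in both charts.

\smallskip
{\it Step 3.} Let $\Theta=\gamma^{2M}|\Phi|^2\in R[t]$. Choose $i_0\geq2$ with $g^{i_0-1}w^{2M}\in\cR(Y)$, and then $d$ with $2d\geq\deg\Theta+2i_0$. Put
$$G_0=0,\qquad G_i=\Theta\rho^{i-1}\ \ (1\leq i<i_0),\qquad G_i=w^{2M}\rho^i\ \ (i_0\leq i\leq d).$$
By $(*)$ we have $G_1\in c^2|y|^2+g\cO$, and $G_i\in g\cO$ for $i\geq2$. Imitating the real rooted series of \cite{hu}, we define
$$p=\sum_{i=0}^d(-1)^i\Lambda^{-i^2}(\rho^i+\varepsilon G_i),\qquad R_k=C+\Lambda^{2k}.$$
The degree of $p$ in $t$ is at most $2d$. We check the other hypotheses of Lemma \ref{pencil} over $X^\circ$, taking first $\Lambda$ large and then $\varepsilon>0$ small.

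As we approach $B$ with $t$ bounded, (2) gives $\Theta=(1+o(1))\,w^{2M}c^2|t-s|^2$ uniformly in $t$. Also $|s|^2\to C$. Hence there is a constant $C_0\geq2$, independent of the large number $\Lambda$, such that
$$C_0^{-1}\leq\Theta/(w^{2M}\rho)\leq C_0$$
on the spheres $|t|^2=R_k$ over some punctured neighborhood of $A$. The rest of $X^\circ$ is compact, so for small $\varepsilon$ we have $0\leq\varepsilon G_i/\rho^i\leq1$ on the spheres over it. In both cases, on the $k$-th sphere the $i$-th term of $p$ is at most $C_0\Lambda^{-(i-k)^2}$ times the $k$-th term in absolute value. So $p$ has the sign $(-1)^k$ there.

Choose $e$ with $h^e=o(g^M)$, and by (b) a regular map $\sigma_0\colon X^\circ\to\R^m$ with $\sigma_0-s=O(h^e)$. For a large constant $a$ the map $\sigma=\sigma_0/(1+ah^e)$ satisfies $|\sigma|^2\leq C+1$ everywhere. In the second chart $\sigma$ tends to $y=0$ at $B$, so the functions $G_i(x,\sigma(x))$ are bounded on $X^\circ$. Since $\sum(-1)^i\Lambda^{-i^2}\rho^i\geq1/2$ for $\rho\leq1$, we get $p(x,\sigma(x))>0$ for small $\varepsilon$.

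By Lemma \ref{pencil}(i) the set $\Omega_x=\{t\,|\,Q_1>0,\ p\geq0\}$ is a smooth disc, starshaped about $\sigma(x)$. Over $B$ we have $\rho=0$ and $p=1-\varepsilon\Lambda^{-1}c^2|y|^2$. So near $B$ the discs $\Omega_x$ are small perturbations of round balls in the coordinate $y$. Together with the balls $p\geq0$ over $B$ they form a compact disc bundle $\Omega\subset W$, on which all $Q_k>0$, and $p$ vanishes transversally on $\partial\Omega$. The gluing map of $W$ is a translation composed with a positive dilation. Therefore $\Omega\cong N\times D^m$.

\smallskip
{\it Step 4.} Let $D$ be the matrix of Lemma \ref{pencil}(ii), say of size $r$, and let
$$N'=\{(\omega,U)\,|\,\omega\in\Omega,\ U^tU=D(\omega)\}.$$
The entries of $D$ are regular near $\Omega$ in both charts. They are positive on $\Omega$, except that the first one vanishes transversally on $\partial\Omega$. So these equations have maximal rank along $N'$. Rescaling the columns of $U$ gives $N'\cong N\times F_0$. Here $F_0$ consists of the $(y,v_1,\dots,v_r)$ such that $v_2,\dots,v_r\in\R^{\ell-1}$ are orthonormal, $v_1$ is orthogonal to them, and $|y|^2+|v_1|^2=1$. This is a sphere bundle over a Stiefel manifold, and it is $(\ell-r-1)$-connected.

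The components of $\psi$ and $U$ generate the function field of the variety $V$ of Lemma \ref{pencil}. Let $V'$ be the normalization of the affine variety which they define. Near any point of $N'$, the chart containing it maps to $V'$ by a dominant unramified morphism. Since $V'$ is normal this morphism is \'etale (\cite{g}, I.9.5). So $N'$ is imbedded as a compact open set of nonsingular real points of $V'$.

Complete $V'$ and resolve its singularities without changing its nonsingular part. Every component of the real part of the resulting projective variety is Zariski dense. But at a real point of $V$ the matrix $D$ is positive definite, so all real points of $V$ are in $N'$. Hence the real part is exactly $N'$. By Lemma \ref{pencil}(ii), $N'\times S^\ell$ is birational to the product of $X$ and an affine space. We take $F=F_0\times S^\ell$ with $\ell$ large.
\end{proof}

The following lemma lets us carry out modifications inside a tubular neighborhood.

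\begin{Lem}\label{tube}
Let $X$ be a compact nonsingular rational algebraic set. Let $S\subset X$ be a disjoint union of closed submanifolds of positive codimension. Suppose that the Zariski closure $A$ of $S$ is nonsingular along $S$, and that $A-S$ is finite. Identify the normal bundle of $S$ with an algebraic vector bundle $\nu\subset S\times\R^k$.

Let $Y_0$ be a nonsingular algebraic set, $B_0\subset Y_0$ a nowhere dense algebraic subset, and $Y_0-B_0\cong\nu-S$ a biregular isomorphism. Suppose that the function $|v|^2$ on $\nu$ extends to a proper regular function on $Y_0$ with zero set $B_0$. Then the manifold obtained from $X$ by replacing a tubular neighborhood of $S$ with $Y_0$ is a modification of $X$.
\end{Lem}

\begin{proof}
Lift the given identification to a continuous bundle map $\nu\to E|_S$, where $E$ is as in Theorem \ref{spray}, and approximate it by a regular bundle map. This gives a regular map $j_0\colon\nu\to X$ which for small $\delta$ imbeds $\{|v|\leq\delta\}$ as a tubular neighborhood of $S$ missing $A-S$. Put $j(v)=j_0(\delta v/(1+|v|^2))$ and $Y_1=Y_0-\{|v|^2=1\}$. Then $j$ is a regular local diffeomorphism $Y_1-B_0\to X-A$.

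The set $S$ is a nonsingular algebraic subset of $X'=X-(A-S)$. So $\cR(X')$ maps onto $\cR(S)$, and the ideal of $S$ generates the conormal bundle of the zero section of $\nu$ under $j^*$. By induction on the order, every regular function on $\nu$ agrees along $S$, to any given order, with a function from $\cR(X')$. The elements of $\cR(Y_1-B_0)$ are quotients of such functions, so (b) holds near $B_0$.

To take care of $A-S$, choose $h_0\in P(X)$ with $h_0\geq0$ and zero set $A-S$, scaled so that $h_0>1$ on $S$. Let
$$Y_2=\{(x,\tau)\in X\times\R\,|\,\tau^2=1-h_0(x),\ \tau\neq0,-1\},\qquad B_2=\{\tau=1\},$$
and let $j$ be the projection on $Y_2$. Near $B_2$ condition (b) follows from the Taylor series of $\sqrt{1-h_0}$. Approximations near $S$ and near $A-S$ can be patched by the function $h_0^n/(h_0^n+h^e)$ with $n\gg e\gg0$, which is $1+O(h^e)$ near $S$ and $O(h^e)$ near $A-S$. So $Y=Y_1\sqcup Y_2$ and $B=B_0\sqcup B_2$ define the required modification.
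\end{proof}

\section{Rational models}

Theorem \ref{kollar} and \cite{k1} show that in dimension three it is projectivity which obstructs Nash's conjecture. In dimension two even nonprojective models are not available, since smooth Moishezon surfaces are projective. The following theorem removes the obstructions in both cases.

\begin{Thm}\label{low}
Let $N$ be a closed connected manifold of dimension $\leq3$, and let $q$ be an integer. Then there is a $q$-connected closed manifold $F$ such that $N\times F$ is diffeomorphic to the real part of a nonsingular projective variety which is rational over $\R$.
\end{Thm}

\begin{proof}
By Theorem \ref{main} it is enough to show that $N$ is a modification of a rational $X$. Circles, $2$-spheres and nonorientable surfaces have rational models. For the orientable surface of genus $n\geq1$, let $A$ consist of $n$ points $a_i$ of $X=S^2$, and let $j_i\colon\R^2\to S^2-a_i$ be inverse stereographic projection. Let $Y_i$ be $\R\P^1\times\R\P^1$ with the points $j_i^{-1}(a_k)$, $k\neq i$, removed, and let $B_i$ be the complement of $\R^2$ in $\R\P^1\times\R\P^1$. Take $Y=\bigsqcup Y_i$ and $B=\bigsqcup B_i$. Since the $j_i$ are biregular, (b) follows by patching with polynomials which equal $0$ or $1$ to high order at the $a_i$. The modification is the connected sum of $n$ tori.

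If $\dim N=3$, let $\mathfrak X$ be the algebraic space of Theorem \ref{kollar}. By Chow's lemma and \cite{h} there is a birational morphism $\pi\colon\tilde X\to\mathfrak X$ with $\tilde X$ nonsingular and projective. It is an isomorphism outside a closed subspace $Z\subset\mathfrak X$ of dimension $\leq1$. Such a $Z$ is a projective scheme, so it has an affine open subset $Z_0\supset Z(\R)$. By \cite{ahhr}, an affine scheme which is \'etale over a closed subspace of a quasi-separated algebraic space is the restriction of an affine scheme \'etale over the whole space. So there is an \'etale map $V\to\mathfrak X$ with $V$ affine and $V\times_{\mathfrak X}Z=Z_0$.

Take $X=\tilde X(\R)$, $A=(\pi^{-1}Z)(\R)$, $Y=V(\R)$, $B=Z_0(\R)$, and let $j$ be induced by $\pi^{-1}$. The local diffeomorphism $Y\to\mathfrak X(\R)$ is injective on $B$, hence near $B$. So (a) holds, and the glued manifold is $\mathfrak X(\R)=N$. The \'etale map $V\times_{\mathfrak X}\tilde X\to\tilde X$ is an isomorphism over $\pi^{-1}Z_0$, hence over all of its infinitesimal neighborhoods. Choose an affine open subset of $\tilde X$ which contains $X$ and misses $\pi^{-1}(Z-Z_0)$. Every function on $V$ then agrees along $A$, to any given order, with a function on this open set. This is (b).
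\end{proof}

\begin{Thm}\label{groups}
Every finitely presented group $G$ is the fundamental group of the real part of a nonsingular projective variety which is rational over $\R$.
\end{Thm}

\begin{proof}
By Theorem \ref{main} with $q=1$ it is enough to find a modification $N$ of a rational $X$ with $\pi_1(N)=G$. We do this in dimension four, using the product of a circle with the topological flop of \cite{bm} and \cite{k2}.

\smallskip
{\it Step 1.} The group $G$ has a finite presentation
$$G=\langle\,a_1,\dots,a_b,\ x_1,\dots,x_n\ |\ x_i=y_i^2\ (1\leq i\leq n),\ \ r_1,\dots,r_l\,\rangle ,$$
where the $y_i$ are words in all the generators and the $r_k$ are words in the $x_i$ alone. To see this, generate $G$ by elements $a_i$ giving a basis of $H_1(G;\Z_2)$ and by elements $g_k$ which are products of squares. Every relator has even exponent sum in each $a_i$, so in the free group it is a product of squares and of letters $g_k$. Introduce a generator $x_i$ for each of the squares that have occurred, and eliminate the $g_k$. We may assume that each $r_k$ has length $\geq2$, allowing unreduced words.

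\smallskip
{\it Step 2.} Let $H=\R\P^4-\R^4$, and let $Z\subset H$ be a union of $b$ small disjoint round $2$-spheres. Blow up $Z$ in $\R\P^4$, and let $H'$ be the strict transform of $H$. It is a one-sided copy of $\R\P^3$ which is dual to $w_1$. So its complement $M$ is orientable. Since $M$ is the union of $\R^4$ and $b$ disjoint hypersurfaces $S^2\times\R$, its fundamental group is free on generators $a_1,\dots,a_b$.

For a relator of length $k$, take $k$ complex lines through $0$ in $\C^2$. In $S^4=\C^2\cup\infty$ they are $2$-spheres which meet at the two {\it multiple points} $0$ and $\infty$. They are complex lines in the chart $z$ at $0$ and also in the chart $z/|z|^2$ at $\infty$. These two charts give opposite orientations, both to $S^4$ and to each $2$-sphere. The complement of the spheres is a $\C^*$-bundle over a $k$ times punctured sphere. So if we kill the fiber, which we call the {\it Hopf circle}, its group becomes $\langle m_1,\dots,m_k\,|\,m_1\cdots m_k\rangle$, where the $m_i$ are meridians.

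Place these configurations, one for each relator, in disjoint balls of $\R^4$. In further disjoint balls place unknotted $2$-spheres $\Sigma_1,\dots,\Sigma_n$ with meridians $x_1,\dots,x_n$. Recall that attaching a thin tube to a surface along an arc changes the group of the complement by identifying the meridians at its two ends, up to a sign which we may choose. Whenever $x_i^{\pm1}$ is a letter of a relator, join the corresponding sphere to $\Sigma_i$ by a tube which identifies its meridian with $x_i^{\pm1}$. Then attach to each $\Sigma_i$ one orientable tube running along a loop which represents $y_i$.

We get an immersion of a union $T$ of $n$ tori in $M$ with trivial normal bundle. After killing the Hopf circles the group of its complement is
$$G'=\langle\,a,x\ |\ [x_i,y_i]\ (1\leq i\leq n),\ \ r_1,\dots,r_l\,\rangle .$$
Parametrize each torus as $S^1\times S^1$ so that the second factor runs once along the last tube. We let the tubes cross the hypersurfaces $S^2\times\R$ transversally, in circles which project to small disjoint circles in $Z$. The projection $f\colon T\to\R\P^4$ is then transverse to $H$, meets it in these circles, and is an imbedding away from the multiple points. We may assume that near the multiple points $f$ and the above charts are affine linear, for affine coordinates on $\R^4$ and on $T=\bigsqcup\R\P^1\times\R\P^1$.

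\smallskip
{\it Step 3.} We make the tori algebraic first, and choose the centers of the blowups afterwards. Approximate $f$ by a map given by five real sections of a line bundle of large degree on $T_\C=\bigsqcup\P^1\times\P^1$. We keep the jets of $f$ to high order at the points over the multiple points, and otherwise choose the sections generically. We still call this map $f$. By the usual dimension count $f_\C$ is an immersion. Apart from the prescribed multiple points, which acquire no further branches, its image has only finitely many transverse double points, none of them on $H$. So the Zariski closure $A_1$ of $f(T)$ consists of $f(T)$ and finitely many isolated points, each the image of two conjugate points of $T_\C$.

The set $f(T)\cap H$ is a nonsingular algebraic curve. Move $Z$ slightly so that it contains this curve. A smooth function vanishing on a compact nonsingular algebraic set can be approximated by regular functions vanishing on it (\cite{ak1}, \S2.8). So we may assume that $Z$ is algebraic. Then $f$ lifts to a regular map into the blowup $X_1$ of $\R\P^4$ along $Z$, and the lift misses $H'$.

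Near a point over a multiple point, the given complex chart composed with $f$ agrees to high order with $(e,e\lambda)$. Here $e$ is a real affine isomorphism onto $\C$, and the constant $\lambda$ is the slope of the line, which we may assume finite. On each torus the indices of these germs $e$ cancel in pairs. So there are regular functions $e,\lambda\colon T\to\C$ with these jets, such that $e$ has no other zeros. We also require the real and imaginary parts of $(e,\lambda)$ to take the values $1,0,0,0$ at the points of $T_\C$ over the isolated points of $A_1$. This does not interfere with approximation on $T$, since some regular function vanishes at these nonreal points and nowhere on $T$.

When $k$ branches of $A_1$ meet, the ideal of each restricts onto the maximal ideal of every other. So functions on the branches which vanish to order $k-1$ come from a function on $A_1$. Hence $(e,e\lambda)=\zeta\circ f$ for a regular map $\zeta\colon\R\P^4\to\C^2$. On $A_1$ it vanishes only at the multiple points, where its derivative is that of the given chart. Add to $\zeta$ a general constant vector times a nonnegative regular function with zero set $A_1$. By Sard's theorem all zeros of $\zeta$ are then nondegenerate and lie off $H$. Regard $\C\P^1$ as the algebraic set $S^2$, and let
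$$X=\{(x,L)\in X_1\times\C\P^1\,|\,\zeta(x)\in L\}.$$
This is a compact nonsingular rational algebraic set. Topologically it is the complex blowup of $X_1$ at the zeros of $\zeta$.

The map $(f,[1:\lambda])$ is a regular imbedding of $T$ in $X$; let $S_1$ be its image. Only real points of $T_\C$ lie over $f(T)$. So this map is biregular onto $S_1$, and the Zariski closure of $S_1$ is nonsingular along $S_1$ and has only finitely many other points.

The exceptional spheres over the multiple points kill the Hopf circles, and the other exceptional spheres do not change the fundamental group. Hence $\pi_1(X-H'-S_1)=G'$. The two blowups on each sphere of Step 2 have opposite orientations, so their effects on the normal Euler number cancel. Thus the normal bundle of $S_1$ is trivial. Frame it so that the parallel copy of the second factor of the $i$-th torus represents $y_i$.

\smallskip
{\it Step 4.} Apply Lemma \ref{tube} to $S=H'\cup S_1$. Over $H'\cong\R\P^3$ take $\nu$ to be the tautological line bundle and $Y_0=\R^4$. This blows $H'$ down to a point, and adding this point to $X-H'-S_1$ does not change the fundamental group. Over $S_1\cong T$ take $\nu=Y_0=T\times\C$, with the isomorphism
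$$(z_1,z_2,v)\mapsto(z_1,\ z_2\,\bar v/v,\ v),\qquad z_1,z_2\in S^1\subset\C,\quad v\neq0 .$$
The boundary of a normal disc of the $i$-th new torus is $x_iy_i^{-2}$. By van Kampen's theorem the resulting modification $N$ of $X$ has
$$\pi_1(N)=G'/\langle\!\langle x_iy_i^{-2}\rangle\!\rangle=G. \qedhere$$
\end{proof}

\begin{Rm}
We have not proved Theorem \ref{low} for all manifolds of dimension $\geq4$. By Theorem \ref{main} it would be enough to show that every closed connected manifold is a modification of a rational algebraic set. The proof of Theorem \ref{low} does apply in any dimension to the real part of a smooth proper rational algebraic space, provided that the space has a projective resolution which is an isomorphism outside a projective subscheme.
\end{Rm}

\end{document}
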